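\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amsthm,amssymb,bbm}
\usepackage[colorlinks]{hyperref}

\newcommand{\mc}{\mathcal}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ind}{\mathbbm{1}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\val}{\mathrm{val}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{A Short Proof Of Parallel Repetition For All 3-Player Games\\ With Binary Inputs, With Exponential Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Girish, Mittal, Raz and Zhan showed that parallel repetition reduces the value of a 3-player game at a polynomial rate when its questions are $(1,0,0)$, $(0,1,0)$ and $(0,0,1)$. We give a one-page proof of their theorem, with an exponential rate. The proof uses only the pigeonhole principle and the inequalities of Jensen and Cauchy--Schwarz.

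Combining their theorem with several earlier ones, they obtained a polynomial bound for all 3-player games with binary inputs. We replace this whole chain by a second short argument, which applies to \textbf{every} finite multiplayer game: if $\val(\mc G)<1$, then $\val(\mc G^{\otimes n})\le e^{-cn}$ for some $c=c(\mc G)>0$. Its only outside ingredient is the coloring Hales--Jewett theorem, applied to an object whose size does not depend on $n$.
\end{abstract}

\section{Introduction}

In a multiplayer game $\mc G$, a referee draws a tuple of questions from a known distribution and hands one question to each player. The players answer without communicating, and a predicate of the questions and answers decides whether they win. The best winning probability they can achieve is the value $\val(\mc G)$. In the repeated game $\mc G^{\otimes n}$, each player sees their questions from $n$ independent copies at once, and all the copies must be won. How fast does $\val(\mc G^{\otimes n})$ decay when $\val(\mc G)<1$? The question goes back to Fortnow, Rompel and Sipser~\cite{FRS94}.

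For two players the decay is exponential, by a theorem of Raz~\cite{Raz98} (see also~\cite{Hol09}). The same rate is conjectured for any number of players. The best general bound has been that of Verbitsky~\cite{Ver96}, which comes from the density Hales--Jewett theorem and tends to zero extremely slowly. More is known for particular classes of games:
\begin{enumerate}
\item \textbf{Connected Games:} The decay is exponential if any two question tuples can be joined by changing one player's question at a time~\cite{DHVY17}. It is at least polynomial under the weaker condition of playerwise connectivity~\cite{GHMRZ22}.
\item \textbf{GHZ and XOR Games:} Games with questions $\{(x,y,z)\in\{0,1\}^3: x+y+z \text{ is even}\}$ satisfy a polynomial bound~\cite{HR20,GHMRZ21}, since improved to $\exp(-n^{\Omega(1)})$~\cite{LLM26}. Exponential bounds hold for the GHZ game itself~\cite{BKM23} and for all XOR games~\cite{BM26}.
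\item \textbf{3-Player Games with Binary Inputs:} The work~\cite{GHMRZ22} reduced this class to the question set $\mc S=\{(1,0,0),(0,1,0),(0,0,1)\}$, and handled $\mc S$ when the answers are bits. Girish, Mittal, Raz and Zhan~\cite{GMRZ22} then handled $\mc S$ with arbitrary answers. A later approach through CSP inverse theorems~\cite{BBKLMM25} also covers this class, but with iterated-logarithmic bounds.
\end{enumerate}

The analysis in~\cite{GMRZ22} is carried out for the following games.

\begin{definition}\label{def:Gk}
In the game $\mc G_k$, the questions to Alice, Bob and Charlie form a uniformly random element of $\mc S$. Their answers are $a\in\{0,1\}^k$, $b\in\{0,1\}^k$ and $c\in[k]$. To win they need $b_c=0$ on $(1,0,0)$, they need $a_c=0$ on $(0,1,0)$, and they need $a_i+b_i\ge1$ for all $i\in[k]$ on $(0,0,1)$.
\end{definition}

\begin{theorem}[\cite{GMRZ22}]\label{thm:gmrz}\leavevmode
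\begin{itemize}
\item[(a)] For some absolute constant $c>0$ and every $k$, we have $\val(\mc G_k^{\otimes n})\le n^{-c}$ once $n$ is large enough.
\item[(b)] Every 3-player game $\mc G$ with binary questions and $\val(\mc G)<1$ has a constant $c>0$ such that $\val(\mc G^{\otimes n})\le n^{-c}$ for all $n$.
\end{itemize}
\end{theorem}

Their proof of (a) uses a change of distribution, an iterative conditioning process controlled by a potential function, and the Level-$k$ inequalities. Part (b) relies in addition on~\cite{Raz98,DHVY17,HR20,GHMRZ21,GHMRZ22}. We prove stronger forms of both parts without any of these. The first is proved in Section~\ref{sec:three}.

\begin{theorem}\label{thm:intro-three}
If $\mc G$ is a 3-player game with question support $\mc S$ and $\val(\mc G)<1$, then there is $c>0$ such that $\val(\mc G^{\otimes n})\le e^{-cn}$ for all $n$. For $\mc G_k$ one can take $c=\frac{1}{18(k+1)^3}$.
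\end{theorem}

For (b), it turns out that the shortest route ignores both the number of players and the shape of the question set. Sections~\ref{sec:swap} and~\ref{sec:ramsey}, which are independent of Section~\ref{sec:three}, prove the conjecture mentioned above.

\begin{theorem}\label{thm:intro-all}
If $\mc G$ is any finite multiplayer game with $\val(\mc G)<1$, then there is $c>0$ such that $\val(\mc G^{\otimes n})\le e^{-cn}$ for all $n$.
\end{theorem}

Both constants depend on the number of possible answers. This is necessary: H\k{a}z{\l}a, Holenstein and Rao~\cite{HHR16} showed that no exponential bound holds uniformly over all answer sets, even for $\mc S$. The constant in Theorem~\ref{thm:intro-all} involves iterated Hales--Jewett numbers, and is far too small for the application to Turing machine lower bounds in~\cite{MR21}.

\subsection{Proof Overview}

Both proofs run one strategy on a bounded number of correlated inputs. By convexity, all of these inputs are won with probability at least a fixed power of the value. We then show that winning all of them is exponentially unlikely.

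\paragraph{Repeat Charlie's answers (Section~\ref{sec:three}).}
Keep Alice's input fixed, and resample the other two inputs more times than Charlie has answers. Wherever Alice holds a $1$, Charlie must repeat an answer. So his answer from one trial is compatible with Bob's answer from another. An observer who sees Charlie's input from the first trial, and Bob's inputs from the other trials, can detect this and deduce that Alice holds a $1$. But the observer's information leaves each such bit of Alice random, so many such deductions are rarely all correct.

Resampling conditioned on one player's input appears, with two samples, in the analysis of the anti-correlation game in~\cite{GHMRZ22}. The use of many copies of a player is also in the spirit of the fact that shareable non-signalling correlations are classical~\cite{MAG06}.

\paragraph{Find swap sets among the winning inputs (Section~\ref{sec:swap}).}
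A swap set is a set of words of questions, built by repeatedly appending copies of two existing letters in either order. Each such step costs one application of Cauchy--Schwarz. Hence every set of inputs that is not exponentially small contains a copy of any fixed swap set.

This step is a form of the doubling argument of~\cite{HHR16}, who used it for question sets that are ``constructible by conditioning'', within the forbidden subgraph method~\cite{FV02}. Braverman and Minzer~\cite{BM26} use a similar gluing operation for XOR games. These are the closest earlier works.

\paragraph{Build a swap set that cannot be won (Section~\ref{sec:ramsey}).}
The forbidden subgraph method looks for an exact copy of the question set among the winning inputs. We ask only that the players' \emph{answers} agree as they would on such a copy. We enforce this one question at a time. The Hales--Jewett theorem makes the answers to a new question $u$ constant, and a player who cannot tell $u$ from an older question does not notice when the two are swapped. The idea of applying Hales--Jewett to a power of the previous configuration, one part at a time, is borrowed from the partite construction of Ne\v{s}et\v{r}il and R\"odl~\cite{NR89}.

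\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$. For $x\in\{0,1\}^n$, let $\one(x)=\{i:x_i=1\}$ and $|x|=|\one(x)|$. The indicator of an event $E$ is $\ind_E$.

\begin{lemma}\label{lem:copies}
If $\xi_1,\dots,\xi_r$ are independent and identically distributed conditioned on a random variable $\eta$, then $\Pr[\xi_1,\dots,\xi_r\in E]\ge\Pr[\xi_1\in E]^r$ for every set $E$.
\end{lemma}
\begin{proof}
The left side equals $\E\big[\Pr[\xi_1\in E\mid\eta]^r\big]$. Apply Jensen's inequality.
\end{proof}

\subsection{Combinatorial Lines}

The following theorem is used only in Section~\ref{sec:ramsey}.

\begin{theorem}[Hales--Jewett~\cite{HJ63}]\label{thm:hj}
For all nonempty finite sets $P$ and $\mc A$ there is $R\ge 1$ such that every coloring $P^R\to\mc A$ is constant on some combinatorial line. A combinatorial line is a family $(w(p))_{p\in P}$ in $P^R$ for which there is a nonempty set $H\subseteq[R]$ such that $w(p)_h=p$ for $h\in H$, while $w(p)_h$ does not depend on $p$ for $h\notin H$.
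\end{theorem}

\subsection{Multi-player Games}

\begin{definition}[Game]
A $t$-player game $\mc G$ consists of nonempty finite sets $\mc X=\mc X^1\times\dots\times\mc X^t$ and $\mc A=\mc A^1\times\dots\times\mc A^t$, a distribution $Q$ on $\mc X$, and a predicate $V:\mc X\times\mc A\to\{0,1\}$. We write $\Sigma=\supp(Q)$.
\end{definition}

Superscripts select a player. For a word $p\in\Sigma^I$, with $I$ a finite set of positions, player $j$ sees $p^j=(p_v^j)_{v\in I}$. A map $f$ from a subset of $\Sigma$ or of $\Sigma^I$ to $\mc A$ is \emph{local} if, for each $j$, the component $f^j(p)$ depends only on $p^j$.

\begin{definition}[Value and repetition]
A strategy for $\mc G$ is a local map $g:\Sigma\to\mc A$. It wins on $s$ if $V(s,g(s))=1$. A strategy for $\mc G^{\otimes n}$ is a tuple of local maps $F_1,\dots,F_n:\Sigma^n\to\mc A$. It wins on $x$ if $V(x_i,F_i(x))=1$ for all $i\in[n]$. The values $\val(\mc G)$ and $\val(\mc G^{\otimes n})$ are the largest winning probabilities under $Q$ and $Q^{\otimes n}$, respectively.
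\end{definition}

Thus $\val(\mc G)<1$ exactly when every strategy loses on some $s\in\Sigma$.

\section{Main Results}

Here are the precise statements that we prove.

\begin{theorem}\label{thm:three}
Let $\mc G$ be a 3-player game with $\val(\mc G)<1$, whose questions are $(1,0,0)$, $(0,1,0)$ and $(0,0,1)$, with positive probabilities $q_1,q_2,q_3$. Suppose that Charlie has $r-1$ possible answers, and let
\[
\theta=\frac{q_1}{q_1+q_2\big(\frac{q_3}{q_2+q_3}\big)^{r-1}}\in(0,1).
\]
Then $\val(\mc G^{\otimes n})\le\exp\big(-q_1(1-\theta)n/(2r^2)\big)$ for every $n$.
\end{theorem}

\begin{theorem}\label{thm:all}
Let $\mc G$ be a $t$-player game with $\val(\mc G)<1$. There is $c>0$, depending only on $Q$ and $\mc A$, such that $\val(\mc G^{\otimes n})\le e^{-cn}$ for every $n$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:gmrz} from these]
Let $a,b,c$ be the three players' answers to the question $0$ in $\mc G_k$. Winning always would require $a_c=b_c=0$ and $a_c+b_c\ge1$, so $\val(\mc G_k)<1$. By Theorem~\ref{thm:three}, $\val(\mc G_k^{\otimes n})\le 1/n$ for all large $n$. This proves (a) with exponent $1$. Part (b) follows from Theorem~\ref{thm:all}, since $e^{-cn}\le n^{-c}$ for all $n$.
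\end{proof}

\section{Repeated Answers Reveal Alice's Input}\label{sec:three}

In this section we prove Theorem~\ref{thm:three}. For answers $a,b,c$ of Alice, Bob and Charlie, write
\begin{itemize}
\item $b\sim c$ if some answer of Alice completes $b,c$ to a win on $(1,0,0)$;
\item $a\sim c$ if some answer of Bob completes $a,c$ to a win on $(0,1,0)$;
\item $a\sim b$ if some answer of Charlie completes $a,b$ to a win on $(0,0,1)$.
\end{itemize}
There is no \emph{triangle}, that is, no triple with $a\sim b$, $b\sim c$ and $a\sim c$. Otherwise the players would always win, by giving these answers on question $0$ and the completing answers on question $1$.

Fix an optimal strategy for $\mc G^{\otimes n}$, and let $f_i(x),g_i(y),h_i(z)$ be the three answers in coordinate $i$. Sample Alice's input $X$. Then sample $(Y^{(1)},Z^{(1)}),\dots,(Y^{(r)},Z^{(r)})$ independently from the distribution of the other two inputs given $X$. We call $(X,Y^{(\ell)},Z^{(\ell)})$ \emph{trial} $\ell$. Let $W$ be the event that all $r$ trials are won. By Lemma~\ref{lem:copies},
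\begin{equation}\label{eq:lower}
\Pr[W]\ge\val(\mc G^{\otimes n})^r .
\end{equation}

The $\ell$-th \emph{view} consists of $Z^{(\ell)}$ and all $Y^{(m)}$ with $m\ne\ell$. A coordinate $i$ is \emph{$\ell$-blank} if all these strings are $0$ at $i$. The $\ell$-th view determines the set
\[
D_\ell=\big\{i\in[n]:\ i\text{ is $\ell$-blank, and } g_i(Y^{(m)})\sim h_i(Z^{(\ell)})\text{ for some }m\ne\ell\big\}.
\]

\begin{lemma}\label{lem:cover}
If $W$ holds, then $D_1\cup\dots\cup D_r=\one(X)$.
\end{lemma}
\begin{proof}
Suppose $X_i=1$. Then every trial asks $(1,0,0)$ at $i$, so $i$ is blank in every view. By the pigeonhole principle, $h_i(Z^{(\ell)})=h_i(Z^{(m)})$ for some $\ell\ne m$. Trial $m$ is won, so $g_i(Y^{(m)})\sim h_i(Z^{(\ell)})$. Hence $i\in D_\ell$.

Conversely, let $i\in D_\ell$, with $m$ as in the definition, and suppose $X_i=0$. Since $i$ is $\ell$-blank, trial $\ell$ asks $(0,1,0)$ at $i$ and trial $m$ asks $(0,0,1)$. Both are won, so $f_i(X)\sim h_i(Z^{(\ell)})$ and $f_i(X)\sim g_i(Y^{(m)})$. Together with $g_i(Y^{(m)})\sim h_i(Z^{(\ell)})$, this is a triangle, a contradiction.
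\end{proof}

\begin{lemma}\label{lem:guess}
Conditioned on the $\ell$-th view, $D_\ell\subseteq\one(X)$ holds with probability $\theta^{|D_\ell|}$.
\end{lemma}
\begin{proof}
The $n$ coordinates of the experiment are independent. They remain so given the view, which reveals a function of each coordinate separately. A coordinate can be $\ell$-blank in exactly two ways. Either $X_i=1$, which has probability $q_1$; or trial $\ell$ asks $(0,1,0)$ and all the others ask $(0,0,1)$, which has probability $q_2(\frac{q_3}{q_2+q_3})^{r-1}$. So each $i\in D_\ell$ has $X_i=1$ with conditional probability $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
On $W$, Lemma~\ref{lem:cover} gives $|X|\le\sum_\ell|D_\ell|$, and $D_\ell\subseteq\one(X)$ for every $\ell$. The function $u\mapsto\theta^{-u}$ is increasing and convex. So by Lemma~\ref{lem:guess},
\[
\E\big[\ind_W\,\theta^{-|X|/r}\big]\le\frac1r\sum_{\ell=1}^r\E\big[\ind_{D_\ell\subseteq\one(X)}\,\theta^{-|D_\ell|}\big]=1 .
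\]
By Cauchy--Schwarz and the inequality $\theta^{1/r}\le1-(1-\theta)/r$,
\[
\Pr[W]^2\le\E\big[\ind_W\,\theta^{-|X|/r}\big]\cdot\E\big[\theta^{|X|/r}\big]\le\big(1-q_1+q_1\theta^{1/r}\big)^n\le e^{-q_1(1-\theta)n/r}.
\]
Combining this with \eqref{eq:lower} proves the theorem.
\end{proof}

\subsection{Improve the dependence on \texorpdfstring{$k$}{k}}

For $\mc G_k$, Theorem~\ref{thm:three} has $1-\theta=1/(2^k+1)$. A different way of sampling the trials makes the dependence on $k$ polynomial and completes Theorem~\ref{thm:intro-three}. This is not needed for Theorem~\ref{thm:gmrz}.

\begin{proposition}
For all $k$ and $n$, we have $\val(\mc G_k^{\otimes n})\le\exp\big(-n/(18(k+1)^3)\big)$.
\end{proposition}
\begin{proof}
Here $r=k+1$. Independently in each coordinate, choose one of three cases. With probability $\frac13$, all trials ask $(1,0,0)$. With probability $\frac{k-1}{3k}$, all trials ask $(0,1,0)$. With probability $\frac{k+1}{3k}$, each trial independently asks $(0,1,0)$ with probability $\frac1{k+1}$, and $(0,0,1)$ otherwise.

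Each trial is uniform on $\mc S^n$, all trials share $X$, and they are i.i.d.\ given the chosen cases. So \eqref{eq:lower} and Lemma~\ref{lem:cover} still hold. The two ways of being $\ell$-blank now have probabilities $\frac13$ and $\frac1{3k}(\frac{k}{k+1})^k\ge\frac1{3ek}$. Thus Lemma~\ref{lem:guess} holds with a new $\theta$ satisfying $1-\theta\ge\frac1{ek+1}\ge\frac1{3(k+1)}$. The final calculation is unchanged.
\end{proof}

\section{Large Sets Contain Swap Sets}\label{sec:swap}

We turn to Theorem~\ref{thm:all}. From now on $\mc G$ is an arbitrary $t$-player game, and we call the elements of $\Sigma=\supp(Q)$ \emph{letters}.

\begin{definition}[Swap set]
A swap set of depth $0$ consists of a single word in which every letter occurs. If $P\subseteq\Sigma^I$ is a swap set of depth $d$ and $a,b\in I$ are distinct positions, then
\[
P_{a,b}=\{(p,p_a,p_b):p\in P\}\ \cup\ \{(p,p_b,p_a):p\in P\}
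\]
is a swap set of depth $d+1$. It has two new positions, called $a^*$ and $b^*$ in this order. We say that the step $(a,b)$ \emph{keeps} in words of the first kind and \emph{swaps} in words of the second kind.
\end{definition}

For $p\in\Sigma^I$ and $\sigma\in I^n$, write $p\circ\sigma=(p_{\sigma_1},\dots,p_{\sigma_n})\in\Sigma^n$.

\begin{lemma}\label{lem:density}
For every swap set $P\subseteq\Sigma^I$ of depth $d$, there is a distribution $\mu$ with support $I$ such that, for all $n$ and all $W\subseteq\Sigma^n$,
\[
\Pr_{\sigma\sim\mu^{\otimes n}}\big[p\circ\sigma\in W\text{ for all }p\in P\big]\ \ge\ Q^{\otimes n}(W)^{2^d}.
\]
\end{lemma}
\begin{proof}
We induct on $d$. If $P=\{p\}$ has depth $0$, let $\mu$ draw $s\sim Q$ and output a uniformly random position at which $p$ has the letter $s$. Then $p\circ\sigma$ has distribution $Q^{\otimes n}$.

Suppose that $\mu$ works for $P$, and consider $P_{a,b}$. Draw $v\sim\mu$. If $v\notin\{a,b\}$, set $v'=v$. Otherwise draw $v'$ afresh from $\mu$ conditioned on $\{a,b\}$. The support of $(v,v')$ consists of the pairs $(e,e)$ for $e\in I$, together with $(a,b)$ and $(b,a)$. Identify these with the positions $e$, $a^*$ and $b^*$, respectively. This defines a distribution $\mu^*$ whose support is the set of all positions of $P_{a,b}$. At the position $(v,v')$, the word $(p,p_a,p_b)$ has the letter $p_v$, and the word $(p,p_b,p_a)$ has the letter $p_{v'}$.

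A sample from $(\mu^*)^{\otimes n}$ is therefore a pair $(\sigma,\sigma')$, and the event to be bounded is that $\sigma$ and $\sigma'$ both lie in
\[
E=\{\tau\in I^n:\ p\circ\tau\in W\text{ for all }p\in P\}.
\]
Each of $\sigma,\sigma'$ has distribution $\mu^{\otimes n}$. They are i.i.d.\ conditioned on the string obtained from $\sigma$ by merging the symbols $a$ and $b$. By Lemma~\ref{lem:copies}, the event has probability at least $\mu^{\otimes n}(E)^2\ge Q^{\otimes n}(W)^{2^{d+1}}$.
\end{proof}

\section{Winning on a Swap Set Implies Value One}\label{sec:ramsey}

The next lemma extracts a strategy for $\mc G$ from any local map on a suitable swap set.

\begin{lemma}\label{lem:ramsey}
For every $T\subseteq\Sigma$, there are a swap set $P$ and a position $o$ with the following property. For every local $f:P\to\mc A$, there is a local $g:T\to\mc A$ such that each $s\in T$ has a \emph{witness}: a word $p\in P$ with $p_o=s$ and $f(p)=g(s)$.
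\end{lemma}
\begin{proof}
We induct on $|T|$. For $T=\varnothing$, any swap set and position will do. Suppose that $(P,o)$ works for $T$, and let $u\in\Sigma\setminus T$. Let $R$ be given by Theorem~\ref{thm:hj} for the alphabet $P$ and the set of colors $\mc A$.

\medskip\noindent\emph{The construction.}
View $P^R\times\{u\}$ as a set of words, each made of $R$ blocks followed by the letter $u$. It is a swap set: concatenate $R$ copies of the initial word of $P$, append $u$, and perform the steps that build $P$ in each block separately. Let $o_h$ be the copy of position $o$ in block $h$, and let $c_0$ be the position of the appended $u$.

For $h=1,\dots,R$ in turn, perform the step $(c_{h-1},o_h)$, and name its new positions $c_h=c_{h-1}^*$ and $d_h=o_h^*$. Let $P^*$ be the resulting swap set. We show that $(P^*,c_R)$ works for $T\cup\{u\}$.

For $w=(w_1,\dots,w_R)\in P^R$, let $\phi_0(w)\in P^*$ be the extension of $(w,u)$ in which all these $R$ steps keep. It has the letter $u$ at $c_0,\dots,c_R$. For $h\in[R]$, let $\phi_h(w)\in P^*$ be the extension in which only step $h$ swaps. Writing $s=(w_h)_o$, we have:
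\begin{equation}\label{eq:swap}
\parbox{0.82\textwidth}{$\phi_h(w)$ is obtained from $\phi_0(w)$ by changing the letters at $c_h,\dots,c_R$ from $u$ to $s$, and the letter at $d_h$ from $s$ to $u$.}
\end{equation}

\medskip\noindent\emph{The answers on $T$.}
Let $f:P^*\to\mc A$ be local. Color each $w\in P^R$ by $f(\phi_0(w))$. By the choice of $R$, there are a combinatorial line $(w(p))_{p\in P}$ and a color $L\in\mc A$ such that
\begin{equation}\label{eq:mono}
f\big(\phi_0(w(p))\big)=L\qquad\text{for all }p\in P.
\end{equation}
Fix $h$ such that $w(p)_h=p$ for all $p$, and define $f'(p)=f\big(\phi_h(w(p))\big)$. Each position of $\phi_h(w(p))$ holds either a fixed letter or the letter at a fixed position of $p$. Hence $f':P\to\mc A$ is local.

The induction hypothesis, applied to $f'$, gives a local $g:T\to\mc A$ and a witness $p(s)\in P$ for each $s\in T$. By \eqref{eq:swap}, the word $\phi_h(w(p(s)))$ has the letter $s$ at $c_R$. Its image under $f$ is $f'(p(s))=g(s)$. So it is a witness for $s$ in $P^*$.

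\medskip\noindent\emph{The answers on $u$.}
Set $g(u)=L$. By \eqref{eq:mono}, any word $\phi_0(w(p))$ is a witness for $u$. It remains to check that $g$ is still local. Suppose that $s^j=u^j$ for some $s\in T$ and some player $j$, and put $w=w(p(s))$. By \eqref{eq:swap}, player $j$ sees the same input in $\phi_h(w)$ as in $\phi_0(w)$. Therefore
\[
g^j(s)=f^j(\phi_h(w))=f^j(\phi_0(w))=L^j=g^j(u).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Take $P\subseteq\Sigma^I$ and $o$ from Lemma~\ref{lem:ramsey} with $T=\Sigma$. Let $d$ be the depth of $P$, and take $\mu$ from Lemma~\ref{lem:density}. These depend only on $Q$ and $\mc A$. Fix an optimal strategy $(F_1,\dots,F_n)$ for $\mc G^{\otimes n}$, and let $W\subseteq\Sigma^n$ be the set on which it wins.

Suppose that $\sigma\in I^n$ has $\sigma_i=o$ for some $i$. The map $f(p)=F_i(p\circ\sigma)$ is local on $P$, so Lemma~\ref{lem:ramsey} gives a strategy $g$ for $\mc G$. Since $\val(\mc G)<1$, it loses on some $s\in\Sigma$. Let $p$ be a witness for $s$. On the input $p\circ\sigma$, coordinate $i$ has question $p_o=s$ and answer $f(p)=g(s)$. Hence $p\circ\sigma\notin W$.

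So the event in Lemma~\ref{lem:density} can hold only if $\sigma$ avoids $o$. This gives
\[
\val(\mc G^{\otimes n})^{2^d}=Q^{\otimes n}(W)^{2^d}\le(1-\mu(o))^n\le e^{-\mu(o)n},
\]
and the theorem follows with $c=\mu(o)/2^d>0$.
\end{proof}

\end{document}
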